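\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Mic}{Mic}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\vol}{vol}
\newcommand{\op}{\mathrm{op}}
\newcommand{\U}{\mathrm U}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\vN}{\mathcal L}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
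\newcommand{\defeq}{\coloneqq}

\title{Factors of finite positive $1$-bounded entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We construct a countable icc group whose von Neumann algebra has finite and
strictly positive $1$-bounded entropy.  Thus a strongly $1$-bounded
$\mathrm{II}_1$ factor can have positive entropy, and every number in
$[0,\infty]$ is the entropy of a separable $\mathrm{II}_1$ factor.  The group
is a direct limit of HNN extensions over finite subgroups.  The upper bound
comes from counting parameters.  For the lower bound, we prove for matrix
microstates a row-and-column amplification theorem, and
combine it with Kesten's formula for the spectrum of a regular tree.
\end{abstract}

\tableofcontents

\section{Introduction}

In how many ways can a tracial von Neumann algebra $M$ be approximated by
matrices?  The \textbf{\boldmath$1$-bounded entropy} $h(M)$, defined by
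Hayes~\cite{Hayes} following Voiculescu~\cite{Voi96} and Jung~\cite{Jung},
is one answer.\footnote{The definition is recalled in \eqref{eq:h}.}  Roughly,
at a small fixed precision one can distinguish $e^{h(M)n^2}$ approximations of
$M$ by $n$-by-$n$ matrices, up to unitary conjugation.  The number
$h(M)\in\{-\infty\}\cup[0,\infty]$ does not depend on a choice of generators,
and $M$ is called \textbf{strongly \boldmath$1$-bounded} when $h(M)<\infty$.

In the cases where $h(M)$ has been computed, it equals $-\infty$, $0$ or
$\infty$.  It has been an open problem whether any other value occurs, that is,
whether finite entropy is really weaker than entropy at most zero (for a recent
statement, see \cite[Section~16]{MacMahon}).  We show that all values occur.

\begin{theorem}
\label{thm:values}
For every $\alpha\in[0,\infty]$ there is a separable $\mathrm{II}_1$ factor
$M$ with $h(M)=\alpha$.
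\end{theorem}

The entropy of a factor scales under passing to corners and matrix algebras,
so one example suffices, and ours comes from a group.  Denote by $\vN(G)$ the
von Neumann algebra of a countable group $G$.  It is a $\mathrm{II}_1$ factor
when $G$ is \textbf{icc}, meaning that $G\ne1$ and that all its nontrivial
conjugacy classes are infinite.

\begin{theorem}[Main theorem]
\label{thm:main}
There is a countable icc group $G$ with $0<h(\vN(G))<\infty$.
\end{theorem}

The group is given explicitly in Section~\ref{sec:group}.  The following table
places Theorem~\ref{thm:main} among the earlier estimates.
\begin{center}
\begin{tabular}{@{}l|c|l@{}}
 the factor $M$ & $h(M)$ & source\\ \hline
 has a Cartan subalgebra or Gamma, or is not prime
  & $\le0$ & \cite{Voi96,Ge,Hayes}\\
 has property~(T) & $<\infty$ & \cite{HJK}\\
 $\vN(\Gamma)$, $\Gamma$ sofic, finitely presented, $\beta_1^{(2)}(\Gamma)=0$
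  & $<\infty$ & \cite{Shl}\\
 $\vN(\F_2)$ & $\infty$ & \cite{Voi96,Jung,Hayes}\\
 $\vN(G)$ & in $(0,\infty)$ & Theorem~\ref{thm:main}
\end{tabular}
\end{center}
The second and third rows are the closest to our result.  They give finite
upper bounds, but no factor covered by them is known to have positive entropy.
Two consequences of our construction are recorded in Section~\ref{sec:proofs}.
The factors $\vN(G)^t$, for $t>0$, are distinguished by their entropy
(Corollary~\ref{cor:fundamental}), and strong $1$-boundedness does not pass to
increasing unions (Corollary~\ref{cor:unions}).

Our group is not finitely generated, and we do not settle the following case of
the problem.  It is related to the sharpness of the bound $e^{O(n^2)}$ of
de~la~Harpe, Robertson and Valette~\cite{HRV} on the number of irreducible
unitary representations of dimension $n$ of a Kazhdan group.

\begin{question}
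Can a $\mathrm{II}_1$ factor with property~(T) have positive $1$-bounded
entropy?
\end{question}

The method resembles the amplification theorem of Lubotzky and
Shomroni~\cite[Theorem~1.6]{LS} for powers of a finite perfect group.  They
place one copy of a generating set along the rows of a table and another along
its columns.  This doubles the number of generators and squares the number of
coordinates.  The loss is controlled by the angle between the fixed spaces of
two subgroups, and the step is iterated.  We prove a statement of this kind for
covering numbers, in which the number of parameters doubles and the precision is
squared.

To state it, denote by $\tr$ the normalized trace on $M_n(\C)$, and let
$\|x\|_2\defeq\tr(x^*x)^{1/2}$.  We write $\diam_2$ and $\diam_\op$ for
diameters in this norm and in the operator norm.  A \textbf{block algebra} is a
unitary conjugate of the algebra of block diagonal matrices in $M_n(\C)$ with
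blocks of some common size $N$; its complex dimension is $nN$.  Its unitary
group $\U(\cA)$ acts on the block algebra $\cA$ by $\Ad(g)v\defeq gvg^{-1}$.
Let $0<\eta\le1$.  We say that $z\in\U(\cA)$ is
\textbf{\boldmath$\eta$-spread in $\cA$} if at most $\eta\dim\cA$ eigenvalues
of $\Ad(z)$ on $\cA$ lie within distance $\eta$ of $1$.  An
\textbf{\boldmath$L$-fold word map} on $\U(\cA)$ is a map
\[
 T(x)=a_1x\,a_2x\cdots a_Lx,\qquad\text{where }a_1,\ldots,a_L\in\U(\cA).
\]
Its \textbf{prefixes} at $x$ are $g_i\defeq a_1x\cdots a_{i-1}x\,a_i$, for
$1\le i\le L$.  We say that $T$ is \textbf{\boldmath$\eta$-regular at $x$} if at
most $\eta\dim\cA$ singular values of $\sum_i\Ad(g_i)$ on $\cA$ lie outside the
open interval $(\eta\sqrt L/2,\,2\sqrt L)$.  For an integer $m\ge2$, denote
\begin{equation}
 \label{eq:parameters}
 \eta_m\defeq4^{-m},\quad
 L_m\defeq4^{m^4},\quad
 \ell_m\defeq2^m\Bigl(1+\frac1m\Bigr),\quad
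 r_m\defeq2^{-\ell_m},\quad
 J_m\defeq\Bigl\lfloor\frac{\ell_{m-1}}{m^4}\Bigr\rfloor-5,
\end{equation}
where $\ell_1\defeq4$.  Note that $\ell_m/\ell_{m-1}\to2$ and that
$J_m\le2^m/m^4$.

\begin{theorem}[Amplification]
\label{thm:amplification}
There are absolute constants $C$ and $m_0$ such that the following holds for
every $m\ge m_0$.  Let $\cB\subseteq\cA$ be block algebras and let
$b,c\in\U(\cA)$, where $c$ commutes with $\cB$ and $cbcb^{-1}$ is
$\eta_m$-spread in $\cA$.  Let $T_1,\ldots,T_{J_m}$ be $L_m$-fold word maps on
$\U(\cB)$, and denote $W\defeq T_{J_m}\circ\cdots\circ T_1$.  Let
$X\subseteq\U(\cB)$, and suppose that $T_j$ is $\eta_m$-regular at
$T_{j-1}\circ\cdots\circ T_1(x)$ for all $x\in X$ and $1\le j\le J_m$.  If
\[
 \diam_2\{x\,b\,W(x):x\in X\}\le r_{m-1},
\]
then $X$ is a union of at most $2^{CJ_m\dim\cA}$ sets $Y$ with
$\diam_2Y\le r_m$.
\end{theorem}

\subsection{Proof overview}

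\paragraph{Amplification.}
In the product $xby$, the unitary $x$ acts on the rows of $b$ and the unitary
$y$ on its columns.  A change of $x$ can be cancelled by a change of $y$ only
along directions in which the fixed spaces of $\Ad(c)$ and $\Ad(bcb^{-1})$ make
a small angle.  There are few such directions, so the product, known to
precision $r$, essentially determines both $x$ and $y$ to precision $r$
(Lemma~\ref{lem:angle}).  The uniform angle bound of \cite[Lemma~3.3]{LS} is not
suitable here, because each of our two fixed spaces must have half the dimension
of the whole space.  We use two involutions, and discard a subspace of small
dimension.

We then put $y=W(x)$.  Each $T_j$ stretches most directions by roughly
$\sqrt{L_m}$, so $W$ stretches them by roughly $1/r$.  Hence $x$ and $W(x)$,
each known to precision $r$, essentially determine $x$ to precision about $r^2$.

\paragraph{The group.}
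We start with a group $Q$ of entropy at most zero.  It contains the coefficients
of all the words, and finite subgroups $C_s\le C_{s+1}\le\cdots$ with
$|C_m|=2^{m-s}$, where $s$ is a large constant.  We adjoin letters $t_m$
commuting with $C_m$, and impose the relations $t_{m-1}=t_mb_mW_m(t_m)$.

\paragraph{The two bounds.}
In an $n$-dimensional approximation, $t_k$ has about $2^{s-k}n^2$ parameters.
Any fixed element of $G$ is a word of length $2^{O(2^k)}$ in $t_k$ and $Q$, so
$O(2^k)$ binary digits of each parameter determine it.  This makes $O(2^sn^2)$
digits in all, for every $k$, and so the entropy is finite.  Conversely, choose
$t_k$ at random.  By Theorem~\ref{thm:amplification}, applied $k-s$ times, the
value of $t_s$ to the fixed precision $r_s$ essentially determines $2^k$ digits
of each parameter of $t_k$.  The proportion of digits lost at step $m$ is
$O(m^{-4})$.  These losses are summable, and so the entropy is positive.

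\subsection*{Sources of the ideas}
Our amplification resembles the scheme of \cite{LS}, whose use of angles follows
\cite{EJ}.  We rely on several familiar ideas.  Covering approximate centralizers
by few balls is the basic technique of \cite{Voi96,Jung,Hayes}.  Microstates for
amalgamated free products were studied in \cite{BDJ}.  Following a small set
along an orbit of an expanding map is standard in the entropy theory of
dynamical systems~\cite{Bowen}.  Long words with free prefixes, as a means of
magnifying a small change of a generator, also appear, as far as we recall, in
the preprint \cite{OpenAI}; we use no result from it.

\section{Preliminaries}
\label{sec:preliminaries}

All constants implied by $O(\cdot)$ are absolute.  Dimensions are complex, and
eigenvalues and singular values are counted with multiplicity.  We regard
$M_n(\C)$ as a Hilbert space with the norm $\|\cdot\|_2$, and $P_E$ is the
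orthogonal projection onto a subspace $E$.  We often use the inequalities
$\|v\|_2\le\|v\|_\op$ and $\|xvy\|_2\le\|x\|_\op\|v\|_2\|y\|_\op$.

\subsection*{Entropy}

Let $\Gamma$ be a countably infinite group.  For a finite set
$F\subseteq\Gamma$ and $\delta>0$, denote by $\Mic_n(\Gamma;F,\delta)$ the set
of maps $\sigma\colon\Gamma\to\U(n)$, called \textbf{microstates}, such that
\[
 \|\sigma(g)\sigma(g')-\sigma(gg')\|_2\le\delta\quad(g,g'\in F),
 \qquad
 |\tr\sigma(g)|\le\delta\quad(1\ne g\in F).
\]
For a finite set $S\subseteq\Gamma$, consider the pseudometric
\[
 d_S(\sigma,\sigma')\defeq
 \min_{v\in\U(n)}\max_{g\in S}\|\sigma(g)-v\sigma'(g)v^{-1}\|_2,
\]
and denote by $\cov_{S,\varepsilon}(Y)$ the least number of sets of
$d_S$-diameter at most $\varepsilon$ that cover $Y$.  Then
\begin{equation}
 \label{eq:h}
 h(\vN(\Gamma))=\sup_{S,\varepsilon}\ \inf_{F,\delta}\ \limsup_{n\to\infty}
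 \frac1{n^2}\ln\cov_{S,\varepsilon}\bigl(\Mic_n(\Gamma;F,\delta)\bigr).
\end{equation}
This is the definition of $h$ by unitary orbits (see \cite[Appendix~A]{Hayes}
and \cite[Section~2]{HJK}), for the generating family of all group elements.
Those papers allow bounded matrices in place of unitary ones.  This makes no
difference, since, by the polar decomposition, a matrix $x$ is within
$\|x^*x-1\|_2$ of a unitary matrix.

For a $\mathrm{II}_1$ factor $M$ and $t>0$, the factor $M^t$ is the corner
$eM_k(M)e$, where $k\ge t$ and $e$ is a projection of normalized trace $t/k$.
Parts (a) and (b) of the next theorem are from \cite{Hayes}, and part (c) is
from \cite[Section~4]{HJK}.

\begin{theorem}[Hayes; Hayes--Jekel--Kunnawalkam Elayavalli]
\label{thm:known}
The entropy $h$ is an invariant of tracial von Neumann algebras, with the
following properties.
\begin{enumerate}
\item[(a)] The hyperfinite $\mathrm{II}_1$ factor has entropy $0$, and
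 $h(\vN(\F_2))=\infty$.  A tensor product of two diffuse algebras has entropy at
 most $0$.
\item[(b)] If $M$ is generated by subalgebras $M_1$ and $M_2$ with diffuse
 intersection, then $h(M)\le h(M_1)+h(M_2)$.
\item[(c)] If $M$ is a $\mathrm{II}_1$ factor and $t>0$, then
 $h(M^t)=t^{-2}h(M)$.
\end{enumerate}
\end{theorem}

\subsection*{Covering block algebras}

In this subsection $\cA\subseteq M_n(\C)$ is a block algebra with blocks of size
$N$, and $d\defeq\dim\cA=nN$.  For $0<\eta\le1$, denote
\[
 \tau(\eta)\defeq2^{-1/\eta}.
\]

\begin{observation}
\label{obs:thin}
Let $E\subseteq\cA$ be a subspace and let $0<\gamma\le1$.  Then $\U(\cA)$ splits
into at most $(5/\gamma)^{2\dim E}$ pieces $Y$ with $\diam_2P_E(Y)\le\gamma$.
If $\dim E\le\eta d$ and $\gamma=\tau(\eta)$, the number of pieces is
$2^{O(d)}$.  Indeed, by comparing volumes, the unit ball of $E$ is covered by
$(1+4/\gamma)^{2\dim E}$ balls of radius $\gamma/2$, and
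$(5/\tau(\eta))^{2\eta d}\le100^d$.
\end{observation}

\begin{observation}
\label{obs:centralizer}
Let $z$ be $\eta$-spread in $\cA$ and let $\gamma>0$.  Then the set of
$v\in\U(\cA)$ with $\|zvz^{-1}-v\|_2\le\gamma$ splits into $2^{O(d)}$ pieces $Y$
with $\diam_2Y\le2\gamma/\eta+\tau(\eta)$.  Indeed, let $E$ be the sum of the
eigenspaces of $\Ad(z)$ for the eigenvalues within distance $\eta$ of $1$.  Each
such $v$ satisfies $\|v-P_Ev\|_2\le\gamma/\eta$, and
Observation~\ref{obs:thin} applies to $E$.
\end{observation}

The next lemma is the well-known comparison of the volumes of the two unit
balls.

\begin{lemma}
\label{lem:volume}
Let $\rho>0$.  Every set $X\subseteq\cA$ with $\diam_2X\le3\rho$ splits into
$2^{O(d)}$ pieces $Y$ with $\diam_\op Y\le\rho$.
\end{lemma}

\begin{proof}
Identify $\cA$ with $\C^d$ by the entries of the blocks, and let
$B_\op\subseteq B_2$ be the unit balls of the two norms.  The ball $B_2$ is
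Euclidean of radius $\sqrt n$, so $\vol B_2=(\pi n)^d/d!\le(\pi e/N)^d$.  Give
the entries independent complex Gaussian distributions of variance $1/N$.  For
an absolute constant $C_0$, each block has operator norm at most $C_0$ with
probability at least $1/2$ \cite[Theorem~4.4.5]{Ver}, so $C_0B_\op$ has
probability at least $2^{-d}$.  The density is at most $(N/\pi)^d$, and hence
$C_0^{2d}\vol B_\op\ge(\pi/(2N))^d$.  Therefore
$\vol B_2/\vol B_\op\le(2eC_0^2)^d$.

Take a maximal subset of $X$ with pairwise distances greater than $\rho/2$ in
the operator norm.  The translates of $(\rho/4)B_\op$ by its points are disjoint
and lie in one translate of $4\rho B_2$, so it has at most
$16^{2d}(2eC_0^2)^d$ points.  The translates of $(\rho/2)B_\op$ by these points
cover $X$.
\end{proof}

\begin{corollary}
\label{cor:small-ball}
A set $X\subseteq\U(\cA)$ with $\diam_2X\le\rho$ has outer Haar measure at most
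$2^{O(d)}\rho^d$.  Indeed, by Szarek's estimate for the covering numbers of the
unitary group~\cite{Szarek}, a ball of radius $\rho$ for the operator norm in
$\U(N)$ has Haar measure at most $(O(\rho))^{N^2}$.  Apply this in each block to
each piece from Lemma~\ref{lem:volume}.
\end{corollary}

\subsection*{Free elements}

\begin{fact}[Kesten~\cite{Kesten}; see also \cite{McKay}]
\label{fact:kesten}
Let $g_1,\ldots,g_L$ be a basis of a free group, where $L\ge16$, and let
$0<\eta\le1$.  The spectral distribution of $|g_1+\cdots+g_L|$ in $\vN(\F_L)$
gives measure at most $\eta/2$ to the complement of
$(\eta\sqrt L/2,\,2\sqrt L)$.  Indeed, its even moments count the closed walks
from a vertex of the $L$-regular tree.  Hence it is the distribution of $|x|$,
where $x$ has density
\[
 \frac{L\sqrt{4(L-1)-x^2}}{2\pi(L^2-x^2)}
 \qquad\text{on }|x|\le2\sqrt{L-1}.
\]
This density is at most $L^{3/2}/(\pi(L-2)^2)\le1/(2\sqrt L)$.
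\end{fact}

We use asymptotic freeness in the following form.

\begin{theorem}[Voiculescu~\cite{Voi98}]
\label{thm:voiculescu}
Fix nontrivial elements $f_1,\ldots,f_l$ of a free group $\F_p$, where $l\ge1$.
Let $u$ be a Haar random element of $\U(N)^p$.  Let
$y_0,\ldots,y_l\in M_N(\C)$ be deterministic matrices, with operator norms
bounded independently of $N$, such that $\tr y_i=0$ for $0<i<l$.  Then
$\tr\bigl(y_0f_1(u)y_1\cdots f_l(u)y_l\bigr)\to0$ in probability as
$N\to\infty$.
\end{theorem}

\section{Amplification}
\label{sec:amplification}

We first separate the rows from the columns.

\begin{lemma}[Rows and columns]
\label{lem:angle}
Let $\cA$ be a block algebra, let $b,c\in\U(\cA)$, and suppose that
$z\defeq cbcb^{-1}$ is $\eta$-spread in $\cA$.  Let $r\ge\tau(\eta)$, and let
$Z$ be a set of pairs $(x,y)$ of elements of $\U(\cA)$ that commute with $c$,
such that
\[
 \diam_2\{xby:(x,y)\in Z\}\le r.
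\]
Then $Z$ splits into $2^{O(\dim\cA)}$ pieces, on each of which both $x$ and $y$
vary by at most $6r/\eta$ in the norm $\|\cdot\|_2$.
\end{lemma}

\begin{proof}
The idea is that a vector close to the fixed spaces of both $c$ and
$c'\defeq bcb^{-1}$ is almost fixed by $z=cc'$.

Fix $(x_0,y_0)\in Z$.  For $(x,y)\in Z$, denote $v\defeq x_0^{-1}x$ and
$w\defeq by_0y^{-1}b^{-1}$.  Then $\Ad(c)$ fixes $v$, and $\Ad(c')$ fixes $w$.
As $xby-x_0by_0=x_0(v-w)by$, we have $\|v-w\|_2\le r$.  Hence
\[
 \|\Ad(z)v-v\|_2=\|\Ad(c')v-v\|_2\le2r.
\]
By Observation~\ref{obs:centralizer}, the set $Z$ splits into $2^{O(\dim\cA)}$
pieces on which $v$, and therefore $x$, varies by at most
$4r/\eta+\tau(\eta)\le5r/\eta$.  On such a piece, $y=b^{-1}x^{-1}(xby)$ varies
by at most $5r/\eta+r\le6r/\eta$.
\end{proof}

Next we show that, after splitting into few pieces, a regular word map behaves
like a dilation.

\begin{lemma}[One word map]
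\label{lem:word}
Let $\cB$ be a block algebra, and let $T$ be an $L$-fold word map on $\U(\cB)$,
where $K\defeq\sqrt L$ satisfies $\eta K\ge4$.  Let $X\subseteq\U(\cB)$ satisfy
$\diam_\op X\le L^{-2}$, and suppose that $T$ is $\eta$-regular at some point of
$X$.  Let $\rho\ge L\tau(\eta)$.
\begin{enumerate}
\item[(a)] If $\diam_\op X\le\rho$, then $X$ splits into $2^{O(\dim\cB)}$ pieces
 $Y$ with $\diam_\op T(Y)\le K\rho$.
\item[(b)] If $\diam_2T(X)\le\rho$, then $X$ splits into $2^{O(\dim\cB)}$ pieces
 $Y$ with $\diam_2Y\le8\rho/(\eta K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T$ be $\eta$-regular at $x\in X$, with prefixes $g_1,\ldots,g_L$ at $x$.
Define a linear operator $D$ on $\cB$ by
\[
 Dv\defeq\sum_{i=1}^Lg_i\,v\,(a_{i+1}x\cdots a_Lx)
 =\Bigl(\sum_{i=1}^L\Ad(g_i)(vx^{-1})\Bigr)T(x).
\]
For $y,y'\in X$, we have the telescoping identity
\[
 T(y)-T(y')=\sum_{i=1}^L
 (a_1y\cdots a_{i-1}y\,a_i)\,(y-y')\,(a_{i+1}y'\cdots a_Ly').
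\]
In each summand, replace the $L-1$ occurrences of $y$ and $y'$ in the outer
factors by $x$.  Each replacement changes the summand by at most
$L^{-2}\|y-y'\|_2$, so
\begin{equation}
 \label{eq:linearization}
 \|T(y)-T(y')-D(y-y')\|_2\le\|y-y'\|_2.
\end{equation}

Multiplication by a unitary is an isometry, so $D$ has the same singular values
as $\sum_i\Ad(g_i)$, and they are at most $L$.  Let $E$ be the sum of the
eigenspaces of $|D|$ for the eigenvalues outside $(\eta K/2,2K)$.  Then
$\dim E\le\eta\dim\cB$, and, for every $v\in\cB$,
\begin{equation}
 \label{eq:singular}
 \frac{\eta K}2\,\|v-P_Ev\|_2\le\|Dv\|_2\le2K\|v\|_2+L\|P_Ev\|_2.
\end{equation}
By Observation~\ref{obs:thin}, split $X$ into $2^{O(\dim\cB)}$ pieces $Y$ with
$\diam_2P_E(Y)\le\tau(\eta)\le\rho/L$.  Let $y,y'$ lie in one piece, and denote
$v\defeq y-y'$.

In case (a) we have $\|v\|_2\le\rho$.  By \eqref{eq:linearization} and
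\eqref{eq:singular},
\[
 \|T(y)-T(y')\|_2\le(2K+1)\rho+\rho\le3K\rho.
\]
It remains to split each $T(Y)$ by Lemma~\ref{lem:volume}, and to take preimages
in $Y$.

In case (b), by the same two inequalities and since $\eta K/2\le L$,
\[
 \frac{\eta K}2\,\|v\|_2\le L\|P_Ev\|_2+\|Dv\|_2\le\rho+\rho+\|v\|_2.
\]
As $\eta K\ge4$, it follows that $\|v\|_2\le8\rho/(\eta K)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:amplification}]
Write $\eta,L,J$ for $\eta_m,L_m,J_m$, and denote
\[
 K\defeq\sqrt L=2^{m^4},\qquad r\defeq r_{m-1},\qquad\rho\defeq6r/\eta.
\]
By \eqref{eq:parameters}, $K^{J+5}\le1/r$ and $r\ge2^{-2^m}$.  For large $m$ we
have $J\ge1$ and $\eta K\ge8$, and also
\begin{equation}
 \label{eq:scales}
 K^J\rho\le\frac6{\eta K^5}\le L^{-2},
 \qquad
 K^{-J}\rho\ge r^2\ge2^{2m^4-4^m}=L\tau(\eta).
\end{equation}
For $Y\subseteq X$ and $0\le j\le J$, denote
$Y_j\defeq T_j\circ\cdots\circ T_1(Y)$, so that $Y_0=Y$ and $Y_J=W(Y)$.  A
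splitting of $Y_j$ induces a splitting of $Y$.  We refine the trivial partition
of $X$ in $2J+1$ rounds.  In each round, every piece is split into
$2^{O(\dim\cA)}$ pieces, and the bounds on diameters from earlier rounds remain
valid.

\emph{Step 1: rows and columns.}
Apply Lemma~\ref{lem:angle} to the pairs $(x,W(x))$ with $x\in X$, and then
apply Lemma~\ref{lem:volume} in $\cB$.  After these two rounds, every piece $Y$
satisfies
\[
 \diam_\op Y_0\le\rho,\qquad\diam_2Y_J\le\rho.
\]

\emph{Step 2: forward.}
For $j=1,\ldots,J-1$ in turn, apply Lemma~\ref{lem:word}(a) to $T_j$ and
$Y_{j-1}$, with $K^{j-1}\rho$ in place of $\rho$.  Its assumptions hold by
induction and by \eqref{eq:scales}.  Afterwards, every piece satisfies
\begin{equation}
 \label{eq:forward}
 \diam_\op Y_j\le K^j\rho\le L^{-2}\qquad(0\le j<J).
\end{equation}

\emph{Step 3: backward.}
Denote $\rho_j\defeq(8/(\eta K))^{J-j}\rho$.  Then $\diam_2Y_J\le\rho_J$, and
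$\rho_j\ge K^{-J}\rho\ge L\tau(\eta)$ for $0\le j\le J$.  For $j=J,\ldots,1$ in
turn, apply Lemma~\ref{lem:word}(b) to $T_j$ and $Y_{j-1}$, with $\rho_j$ in
place of $\rho$.  This is allowed by \eqref{eq:forward}, and it gives
$\diam_2Y_{j-1}\le\rho_{j-1}$ for the new pieces.

We end with $2^{O(J\dim\cA)}$ pieces $Y$, each with $\diam_2Y\le\rho_0$.  Since
$Jm^4\ge\ell_{m-1}-6m^4$ and $J\le2^m/m^4$,
\[
 \log_2(1/\rho_0)\ge\ell_{m-1}+Jm^4-(J+1)(2m+3)
 \ge2\ell_{m-1}-O(2^m/m^3).
\]
On the other hand, $2\ell_{m-1}-\ell_m=2^m/(m(m-1))$.  Hence $\rho_0\le r_m$ for
large $m$.
\end{proof}

\section{The group}
\label{sec:group}

From now on, $s\ge m_0$ is a sufficiently large absolute integer.  The constants
implied by $O(\cdot)$ do not depend on it.  Let $A$ be the free group on the
letters
\[
 a_{m,j,i}\qquad(m>s,\quad1\le j\le J_m,\quad1\le i\le L_m).
\]
For $m>s$, let $D_m\defeq\langle b_m,c_m\mid c_m^2\rangle\cong\Z*\Z/2\Z$.
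Denote
\[
 Q\defeq A\times\bigoplus_{m>s}D_m,
 \qquad
 C_m\defeq\langle c_{s+1},\ldots,c_m\rangle\cong(\Z/2\Z)^{m-s}\quad(m\ge s).
\]
The group $Q$ is icc and residually finite, as each of its direct factors is.
It is a product of two infinite groups, so, by Theorem~\ref{thm:known}(a),
\begin{equation}
 \label{eq:Q-zero}
 h(\vN(Q))\le0.
\end{equation}
For $m\ge s$, adjoin to $Q$ a letter that commutes with $C_m$:
\[
 G_m\defeq Q*_{C_m}\bigl(C_m\times\langle t_m\rangle\bigr),
 \qquad\text{where }\langle t_m\rangle\cong\Z.
\]
For $m>s$, define elements of $G_m$ by $x_{m,0}\defeq t_m$ and
\begin{equation}
 \label{eq:x}
 x_{m,j}\defeq a_{m,j,1}\,x_{m,j-1}\;a_{m,j,2}\,x_{m,j-1}\cdots
 a_{m,j,L_m}\,x_{m,j-1}\qquad(1\le j\le J_m).
\end{equation}
They commute with $C_m$, and $b_m$ commutes with $C_{m-1}$.  Hence there is a
homomorphism $G_{m-1}\to G_m$ that is the identity on $Q$ and satisfies
\begin{equation}
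 \label{eq:bond}
 t_{m-1}\longmapsto t_m\,b_m\,x_{m,J_m}.
\end{equation}
We define $G\defeq\varinjlim G_m$.  This is a countable group containing $Q$.
The images of an element of $G_m$ in the later groups $G_k$ and in $G$ keep its
name.

\begin{observation}
\label{obs:icc}
The group $G$ is icc.  Indeed, an element $g$ with a finite conjugacy class
commutes with a nontrivial power $q$ of $b_{s+1}$.  Then, for some $k$, a
preimage of $g$ in $G_k$ commutes with $q$.  The Bass--Serre tree of $G_k$ has
finite edge stabilizers, and $q$ has infinite order, so the only vertex fixed by
$q$ is the one with stabilizer $Q$.  The preimage of $g$ therefore fixes this
vertex.  Thus $g\in Q$, and $g=1$ because $Q$ is icc.
\end{observation}

\begin{observation}
\label{obs:prefixes}
Let $s<m\le k$ and $1\le j\le J_m$.  Consider in $G_k$ the prefixes
\[
 g_i\defeq a_{m,j,1}\,x_{m,j-1}\cdots a_{m,j,i-1}\,x_{m,j-1}\,a_{m,j,i}
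 \qquad(1\le i\le L_m).
\]
They freely generate a free group that commutes with $C_m$ and meets it
trivially.  Indeed, map $G_k$ onto the free group on
$a_{m,j,1},\ldots,a_{m,j,L_m}$ by killing $t_k$, all the groups $D_{m'}$, and
the other letters of $A$.  By \eqref{eq:x} and \eqref{eq:bond}, the element
$x_{m,j-1}$ is a word in the killed generators.  So $C_m$ is killed, and the
images $a_{m,j,1}\cdots a_{m,j,i}$ of the elements $g_i$ form a basis.
\end{observation}

\section{The lower bound}
\label{sec:lower}

\subsection*{Random representations}

Fix $k>s$, and a decreasing sequence of normal subgroups of finite index in $Q$
with trivial intersection.  Let $\pi\colon Q\to\U(n)$ run over the regular
representations of the corresponding quotients.  In this section, $n\to\infty$
along this sequence, with $k$ fixed.  For each $1\ne q\in Q$, we have
$\tr\pi(q)=0$ for all large $n$.

In particular, for large $n$ the restriction of $\pi$ to $C_k$ is a multiple of
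the regular representation.  So, for $s\le m\le k$, the commutant $\cA_m$ of
$\pi(C_m)$ is a block algebra, with one block for each character of $C_m$, and
\[
 M_n(\C)=\cA_s\supseteq\cdots\supseteq\cA_k,\qquad\dim\cA_m=2^{s-m}n^2.
\]
The orthogonal projection onto $\cA_m$ is
$|C_m|^{-1}\sum_{c\in C_m}\Ad(\pi(c))$, and $\Ad(g)$ has trace $n^2|\tr g|^2$
on $M_n(\C)$.  Hence, for $g\in\U(\cA_m)$,
\begin{equation}
 \label{eq:trace}
 \text{the normalized trace of $\Ad(g)$ on $\cA_m$ equals }
 \sum_{c\in C_m}|\tr(g\pi(c))|^2.
\end{equation}

For $p\ge1$ and $u\in\U(\cA_k)^p$, denote by $\sigma_u$ the representation of
$Q*_{C_k}(C_k\times\F_p)$ that extends $\pi$ and sends the basis of $\F_p$ to
$u$.  For $p=1$ this is a representation of $G_k$.  Larger $p$ is needed only
for Corollary~\ref{cor:unions}.  The next lemma is a form of asymptotic freeness
with amalgamation (compare \cite{BDJ}).

\begin{lemma}
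\label{lem:traces}
Let $1\ne g\in Q*_{C_k}(C_k\times\F_p)$, and let $u$ be Haar random.  Then
$\tr\sigma_u(g)\to0$ in probability.
\end{lemma}

\begin{proof}
We may assume that $g\notin Q$.  Then $g=q_0f_1q_1\cdots f_lq_l$ with $l\ge1$,
where $1\ne f_i\in\F_p$, $q_i\in Q$, and $q_i\notin C_k$ for $0<i<l$.  Write all
matrices in blocks indexed by the characters $\chi$ of $C_k$.  The diagonal
blocks $u_\chi$ of $u$ are independent Haar random $p$-tuples.  The number
$\tr\sigma_u(g)$ is a fixed linear combination of terms
\[
 \tr\bigl(y_0f_1(u_{\chi_1})y_1\cdots f_l(u_{\chi_l})y_l\bigr),
\]
where $y_i$ is a block of $\pi(q_i)$, in position $(\chi_i,\chi_{i+1})$ when
$0<i<l$.  If $\chi_i=\chi_{i+1}$, then the normalized trace of $y_i$ is
$\sum_{c\in C_k}\chi_i(c)\tr\pi(cq_i)$, which is $0$ for large $n$.  If
$\chi_i\ne\chi_{i+1}$, write $y_i$ as the sum of a scalar and a matrix of trace
zero, and expand.  Consecutive factors $f_i(u_{\chi_i})$ separated by scalars
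multiply to a nontrivial word in the independent unitaries, since adjacent ones
involve disjoint sets of them.  Thus Theorem~\ref{thm:voiculescu} applies to
every resulting term.
\end{proof}

Now let $p=1$.  For $s<m\le k$ and $1\le j\le J_m$, let $T_{m,j}$ be the
$L_m$-fold word map on $\U(\cA_m)$ with coefficients $\pi(a_{m,j,i})$.  By
\eqref{eq:x}, it sends $\sigma_u(x_{m,j-1})$ to $\sigma_u(x_{m,j})$.  Denote by
$\Omega$ the set of $u\in\U(\cA_k)$ such that $T_{m,j}$ is $\eta_m$-regular at
$\sigma_u(x_{m,j-1})$ for all these $m$ and $j$.

\begin{lemma}
\label{lem:good}
The Haar measure of $\Omega$ tends to $1$.  Moreover, for all large $n$, the
unitary $\pi(c_mb_mc_mb_m^{-1})$ is $\eta_m$-spread in $\cA_{m-1}$ for every
$s<m\le k$, and $\pi(b_{s+1})$ is $\eta_s$-spread in $M_n(\C)$.
\end{lemma}

\begin{proof}
Fix $m$ and $j$, let $g_i$ be as in Observation~\ref{obs:prefixes}, and consider
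the operator $R\defeq\sum_i\Ad(\sigma_u(g_i))$ on $\cA_m$.  Let $w$ be a
nontrivial reduced word in the elements $g_i$.  Then $wc\ne1$ in $G_k$ for all
$c\in C_m$.  By \eqref{eq:trace} and Lemma~\ref{lem:traces}, the normalized
trace of $\Ad(\sigma_u(w))$ on $\cA_m$ tends to $0$ in probability.  Hence the
moments of $R^*R$ converge in probability to those of
$|g_1+\cdots+g_{L_m}|^2$ in the free group.  As $\|R\|\le L_m$, the distribution
of the singular values of $R$ converges weakly, in probability, to the
distribution in Fact~\ref{fact:kesten}.  The complement of
$(\eta_m\sqrt{L_m}/2,2\sqrt{L_m})$ is closed, and it has measure at most
$\eta_m/2$ for the limit.  So, with probability tending to $1$, it contains at
most $\eta_m\dim\cA_m$ singular values.  There are finitely many pairs $(m,j)$,
and the first claim follows.

No nontrivial power of $z\defeq c_mb_mc_mb_m^{-1}$ lies in $C_{m-1}$, and $z$
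has infinite order.  By \eqref{eq:trace}, the eigenvalues of $\Ad(\pi(z))$ on
$\cA_{m-1}$ therefore become equidistributed on the unit circle.  The closed arc
$|\lambda-1|\le\eta_m$ has measure at most $\eta_m/2$, so $\pi(z)$ is
$\eta_m$-spread for large $n$.  The same argument applies to $b_{s+1}$.
\end{proof}

\subsection*{Iterating the amplification}

\begin{proposition}
\label{prop:iteration}
For every $k>s$ and all large $n$, a set $Y\subseteq\Omega$ with
$\diam_2\{\sigma_u(t_s):u\in Y\}\le r_s$ has outer Haar measure at most
$2^{-3\cdot2^{s-2}n^2}$.
\end{proposition}

\begin{proof}
For $s\le m\le k$, denote by $\mu_m$ the supremum of the outer measures of the
sets $Y\subseteq\Omega$ with $\diam_2\{\sigma_u(t_m):u\in Y\}\le r_m$.  Since
$\sigma_u(t_k)=u$ and $\ell_k\dim\cA_k\ge2^sn^2$,
Corollary~\ref{cor:small-ball} gives
\[
 \mu_k\le2^{O(n^2)}\,2^{-2^sn^2}.
\]
Let $s<m\le k$, and let $Y$ be one of the sets in the definition of $\mu_{m-1}$.
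We apply Theorem~\ref{thm:amplification} with
\[
 (\cA,\cB,b,c)=(\cA_{m-1},\cA_m,\pi(b_m),\pi(c_m)),\qquad
 T_j=T_{m,j},\qquad X=\{\sigma_u(t_m):u\in Y\}.
\]
By \eqref{eq:bond}, $xbW(x)=\sigma_u(t_{m-1})$ for $x=\sigma_u(t_m)$.  The other
assumptions hold by Lemma~\ref{lem:good} and the definition of $\Omega$.  As
$J_m\dim\cA_{m-1}\le2^{s+1}n^2/m^4$, we obtain
\[
 \mu_{m-1}\le2^{C2^{s+1}n^2/m^4}\,\mu_m.
\]
Multiplying these inequalities and using $\sum_{m>s}m^{-4}\le s^{-3}$,
\[
 \log_2\mu_s\le-2^sn^2\bigl(1-2Cs^{-3}-O(2^{-s})\bigr).
\]
The last factor does not depend on $k$, and it is at least $3/4$ for large $s$.
\end{proof}

\begin{proposition}
\label{prop:lower}
We have $h(\vN(G))\ge2^{s-2}$.
\end{proposition}

\begin{proof}
Denote $S\defeq\{b_{s+1},t_s\}$ and $\varepsilon\defeq\eta_sr_s/12$.  Let
$F\subseteq G$ be finite and let $\delta>0$.  As $G$ is a direct limit, there is
a $k>s$ such that the elements $g\in S\cup F\cup FF$ have preimages
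$\tilde g\in G_k$ with $\tilde g\,\tilde g'=\widetilde{gg'}$ for all
$g,g'\in F$, where the preimages of $b_{s+1}$ and $t_s$ are the elements with
the same names.  For $u\in\U(\cA_k)$, define $\hat\sigma_u\colon G\to\U(n)$ by
$\hat\sigma_u(g)\defeq\sigma_u(\tilde g)$ for these elements $g$, and by
$\hat\sigma_u(g)\defeq1$ for all others.  If $g\ne1$, then $\tilde g\ne1$.
Hence, by Lemmas~\ref{lem:traces} and~\ref{lem:good}, for large $n$ the set
\[
 \Omega'\defeq\{u\in\Omega:\hat\sigma_u\in\Mic_n(G;F,\delta)\}
\]
has measure at least $1/2$.

Let $Y\subseteq\Omega'$ be such that the microstates $\hat\sigma_u$ with
$u\in Y$ form a set of $d_S$-diameter at most $\varepsilon$.  Fix $u_0\in Y$,
and for each $u\in Y$ choose $v_u\in\U(n)$ with
\[
 \|\sigma_u(g)-v_u\sigma_{u_0}(g)v_u^{-1}\|_2\le\varepsilon\qquad(g\in S).
\]
The unitary $z\defeq\sigma_u(b_{s+1})=\pi(b_{s+1})$ does not depend on $u$, so
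$\|zv_uz^{-1}-v_u\|_2\le\varepsilon$.  By Lemma~\ref{lem:good} and
Observation~\ref{obs:centralizer}, the set $Y$ splits into $2^{O(n^2)}$ pieces
on which $v_u$ varies by at most $2\varepsilon/\eta_s+\tau(\eta_s)$.  On such a
piece, $\sigma_u(t_s)$ varies by at most
\[
 2\varepsilon+2\bigl(2\varepsilon/\eta_s+\tau(\eta_s)\bigr)
 \le r_s/2+2^{1-4^s}\le r_s.
\]
By Proposition~\ref{prop:iteration}, and as $s$ is large, the outer measure of
$Y$ is at most
\[
 2^{O(n^2)}\,2^{-3\cdot2^{s-2}n^2}\le2^{-2^{s-1}n^2}.
\]
Therefore
$\cov_{S,\varepsilon}(\Mic_n(G;F,\delta))\ge\frac12\,2^{2^{s-1}n^2}$ for
infinitely many $n$.  The pair $(S,\varepsilon)$ does not depend on
$(F,\delta)$, so \eqref{eq:h} gives $h(\vN(G))\ge2^{s-1}\ln2\ge2^{s-2}$.
\end{proof}

\section{The upper bound}
\label{sec:upper}

Here we must treat all microstates, and not only those that come from
representations.  The following lemma takes the place of the formula for
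$\dim\cA_k$.

\begin{lemma}
\label{lem:almost-fixed}
Let $w_1,\ldots,w_N\in\U(n)$ satisfy $|\tr(w_i^{-1}w_j)|^2\le1/N$ for $i\ne j$.
There is a subspace $E\subseteq M_n(\C)$ with $\dim E\le8n^2/N$ such that
\[
 \|x-P_Ex\|_2\le\max_i\|w_ixw_i^{-1}-x\|_2\qquad\text{for all }x\in M_n(\C).
\]
\end{lemma}

\begin{proof}
Denote $\Phi\defeq N^{-1}\sum_i\Ad(w_i)$ and $\Psi\defeq(\Phi+\Phi^*)/2$.  The
sum of the squares of the eigenvalues of $\Psi$ is at most the trace of
$\Phi^*\Phi$, which is
\[
 \frac{n^2}{N^2}\sum_{i,j}|\tr(w_i^{-1}w_j)|^2\le\frac{2n^2}N.
\]
So the sum $E$ of the eigenspaces of $\Psi$ for the eigenvalues at least $1/2$
has dimension at most $8n^2/N$.  As $\Psi$ is a contraction,
\[
 \frac12\|x-P_Ex\|_2^2\le\langle x-\Psi x,x\rangle
 =\frac1{2N}\sum_i\|w_ixw_i^{-1}-x\|_2^2.\qedhere
\]
\end{proof}

\begin{proposition}
\label{prop:upper}
We have $h(\vN(G))\le2^{s+7}$.
\end{proposition}

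\begin{proof}
Let $S\subseteq G$ be finite and let $0<\varepsilon<1$.  There are $m_1\ge s$
and $\Lambda\ge1$ such that each element of $S$ is a word of length at most
$\Lambda$ in $t_{m_1}^{\pm1}$ and elements of $Q$.  By \eqref{eq:x} and
\eqref{eq:bond}, the element $t_{m-1}$ is a word in $t_m$ and elements of $Q$ of
length at most
\[
 2+(2L_m)^{J_m}\le2^{3\cdot2^m}.
\]
Let $k\ge m_1$.  By repeated substitution, each $g\in S$ is given by a word
$w_g$ of length at most $\Lambda_k\defeq2^{6\cdot2^k}\Lambda$ in $t_k^{\pm1}$
and the elements of a finite set $S'\subseteq Q$.  We may assume that
$C_k\subseteq S'$.  Denote $\gamma\defeq\varepsilon/(9\Lambda_k)$.

By \eqref{eq:Q-zero} and \eqref{eq:h}, there are a finite set $F'\subseteq Q$
and $\delta'>0$ such that
$\cov_{S',\gamma}(\Mic_n(Q;F',\delta'))\le2^{n^2}$ for all large $n$.  Choose a
finite set $F\subseteq G$ containing $F'$, and $0<\delta\le\delta'$, so that,
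for every $n$, each $\sigma\in\Mic_n(G;F,\delta)$ has the following properties.
\begin{enumerate}
\item[(i)] For $g\in S$, the unitary $\sigma(g)$ is within $\gamma$ of the value
 of $w_g$ at $\sigma(t_k)^{\pm1}$ and $(\sigma(q))_{q\in S'}$.
\item[(ii)] $\|\sigma(c)\sigma(t_k)\sigma(c)^{-1}-\sigma(t_k)\|_2\le\gamma$ for
 all $c\in C_k$.
\item[(iii)] $|\tr(\sigma(c)^{-1}\sigma(c'))|^2\le1/|C_k|$ for all distinct
 $c,c'\in C_k$.
\end{enumerate}
This is possible because only finitely many products and traces are involved.

For large $n$, split $\Mic_n(G;F,\delta)$ into at most $2^{n^2}$ sets of
$d_{S'}$-diameter at most $\gamma$, according to the restrictions to $Q$.  Let
$Y$ be one of them, and fix $\sigma_0\in Y$.  Conjugating a microstate affects
neither $d_S$ nor (i)--(iii), so we may assume that
$\|\sigma(q)-\sigma_0(q)\|_2\le\gamma$ for all $\sigma\in Y$ and $q\in S'$.  By
(ii), conjugation by $\sigma_0(c)$ moves $\sigma(t_k)$ by at most $3\gamma$, for
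every $c\in C_k$.  By (iii) and Lemma~\ref{lem:almost-fixed}, all the unitaries
$\sigma(t_k)$ with $\sigma\in Y$ are within $3\gamma$ of one subspace $E$ with
$\dim E\le8\cdot2^{s-k}n^2$.

By Observation~\ref{obs:thin}, the set $Y$ splits into at most
$(5/\gamma)^{2\dim E}$ pieces on which $\sigma(t_k)$ varies by at most
$7\gamma$.  On such a piece, $\sigma(q)$ varies by at most $2\gamma$ for
$q\in S'$.  Hence, by (i), $\sigma(g)$ varies by at most
$7\gamma\Lambda_k+2\gamma\le\varepsilon$ for $g\in S$.  Therefore
\begin{align*}
 \limsup_{n\to\infty}\frac1{n^2}\log_2
 \cov_{S,\varepsilon}\bigl(\Mic_n(G;F,\delta)\bigr)
 &\le1+16\cdot2^{s-k}\log_2(45\Lambda_k/\varepsilon)\\
 &=1+96\cdot2^s+16\cdot2^{s-k}\log_2(45\Lambda/\varepsilon).
\end{align*}
For large $k$ the right side is at most $2^{s+7}$.  As $S$ and $\varepsilon$
were arbitrary, the proposition follows from \eqref{eq:h}.
\end{proof}

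\section{Proofs of the main theorems}
\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The group $G$ of Section~\ref{sec:group} is countable, and it is icc by
Observation~\ref{obs:icc}.  By Propositions~\ref{prop:lower}
and~\ref{prop:upper}, we have $2^{s-2}\le h(\vN(G))\le2^{s+7}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:values}]
The values $0$ and $\infty$ occur by Theorem~\ref{thm:known}(a).  For
$0<\alpha<\infty$, let $t\defeq(h(\vN(G))/\alpha)^{1/2}$.  Then
$h(\vN(G)^t)=\alpha$ by Theorem~\ref{thm:known}(c).
\end{proof}

The first factors with trivial fundamental group were found by Popa~\cite{Popa},
by means of rigidity.  For our example this property follows from counting
microstates.

\begin{corollary}
\label{cor:fundamental}
The factors $\vN(G)^t$, for $t>0$, are pairwise nonisomorphic.  Indeed, their
entropies $t^{-2}h(\vN(G))$ are distinct.
\end{corollary}

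\begin{corollary}
\label{cor:unions}
There is a separable $\mathrm{II}_1$ factor that is generated by an increasing
sequence of strongly $1$-bounded subfactors and is not strongly $1$-bounded.
\end{corollary}

\begin{proof}
For $p\ge1$, let $H_p$ be the direct limit over $k$ of the groups
$Q*_{C_k}(C_k\times\F_p)$, where \eqref{eq:bond} is applied to each of the $p$
letters separately.  Then $G=H_1\le H_2\le\cdots$; denote the union by $H$.  The
proof of Observation~\ref{obs:icc} shows that each $H_p$ is icc, and hence so is
$H$.  The group $H_p$ is generated by $p$ copies of $G$, all containing $Q$.  By
Theorem~\ref{thm:known}(b), $h(\vN(H_p))\le p\,h(\vN(G))<\infty$.

Fix $p$, and let $S\subseteq H$ consist of $b_{s+1}$ and the first $p$ copies of
$t_s$.  We follow the proof of Proposition~\ref{prop:lower}, with the same
$\varepsilon$.  Given $F\subseteq H$ and $\delta$, choose the preimages in
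$Q*_{C_k}(C_k\times\F_{p'})$ for some $k>s$ and $p'\ge p$.  By
Lemmas~\ref{lem:traces} and~\ref{lem:good}, for large $n$ the tuples
$u\in\Omega^{p'}$ that give microstates in $\Mic_n(H;F,\delta)$ have measure at
least $1/2$.  As before, a set of such tuples of $d_S$-diameter at most
$\varepsilon$ splits into $2^{O(n^2)}$ pieces, on which the image of each of the
first $p$ copies of $t_s$ varies by at most $r_s$.  The image of the $i$th copy
depends only on the $i$th coordinate of $u$.  So
Proposition~\ref{prop:iteration} applies to the first $p$ coordinate projections
of a piece, and the piece has outer measure at most $2^{-3p\cdot2^{s-2}n^2}$.
It follows that $h(\vN(H))\ge p\,2^{s-2}$ for every $p$, that is,
$h(\vN(H))=\infty$.
\end{proof}

\appendix
\section*{Glossary of Notation}
\addcontentsline{toc}{section}{Glossary of Notation}

{\footnotesize
\begin{tabular}{@{}l@{\quad}p{0.68\textwidth}@{}}
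$\vN(\Gamma),\ h$ & group von Neumann algebra and $1$-bounded entropy,
 \eqref{eq:h}\\
$\Mic_n,\ d_S,\ \cov_{S,\varepsilon}$ & microstates, distance up to conjugation,
 and covering number, Section~\ref{sec:preliminaries}\\
$\tr,\ \|\cdot\|_2$ & normalized trace and the associated norm\\
$\diam_2,\ \diam_\op$ & diameter for $\|\cdot\|_2$ and for the operator norm\\
$\cA,\ \cB,\ \U(\cA)$ & block algebras, and the unitary group of $\cA$\\
$\eta_m,L_m,\ell_m,r_m,J_m$ & the parameters of step $m$,
 \eqref{eq:parameters}\\
$\tau(\eta)$ & $2^{-1/\eta}$\\
$Q,\ C_m$ & the group of coefficients and its subgroup of order $2^{m-s}$\\
$t_m,\ G_m,\ G$ & a letter commuting with $C_m$, the extension of $Q$ by it, and
 the direct limit\\
$\pi,\ \cA_m$ & a finite-dimensional representation of $Q$, and the commutant of
 $\pi(C_m)$\\
$\sigma_u,\ \Omega$ & the extension of $\pi$ with $t_k\mapsto u$, and the set of
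 $u$ at which all the word maps are regular
\end{tabular}}

\begin{thebibliography}{99}

\bibitem{Bowen}
R.~Bowen, \emph{Entropy for group endomorphisms and homogeneous spaces},
Trans. Amer. Math. Soc. 153 (1971), 401--414.

\bibitem{BDJ}
N.~Brown, K.~Dykema and K.~Jung, \emph{Free entropy dimension in amalgamated
free products}, Proc. London Math. Soc. 97 (2008), 339--367.

\bibitem{EJ}
M.~Ershov and A.~Jaikin-Zapirain, \emph{Property (T) for noncommutative
universal lattices}, Invent. Math. 179 (2010), 303--347.

\bibitem{Ge}
L.~Ge, \emph{Applications of free entropy to finite von Neumann algebras, II},
Ann. of Math. 147 (1998), 143--157.

\bibitem{HRV}
P.~de~la~Harpe, A.~G.~Robertson and A.~Valette, \emph{On the spectrum of the sum
of generators for a finitely generated group}, Israel J. Math. 81 (1993),
65--96.

\bibitem{Hayes}
B.~Hayes, \emph{$1$-bounded entropy and regularity problems in von Neumann
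algebras}, Int. Math. Res. Not. (2018), no.~1, 57--137.

\bibitem{HJK}
B.~Hayes, D.~Jekel and S.~Kunnawalkam Elayavalli, \emph{Property (T) and strong
$1$-boundedness for von Neumann algebras}, J. Inst. Math. Jussieu (2025).

\bibitem{Jung}
K.~Jung, \emph{Strongly $1$-bounded von Neumann algebras}, Geom. Funct. Anal. 17
(2007), 1180--1200.

\bibitem{Kesten}
H.~Kesten, \emph{Symmetric random walks on groups}, Trans. Amer. Math. Soc. 92
(1959), 336--354.

\bibitem{LS}
A.~Lubotzky and Y.~Shomroni, \emph{Expansion in powers of simple groups of Lie
type}, arXiv:2611.21492 (2026).

\bibitem{MacMahon}
C.~MacMahon, \emph{$1$-bounded entropy for $C^*$-algebras}, arXiv:2608.15409
(2026).

\bibitem{McKay}
B.~D.~McKay, \emph{The expected eigenvalue distribution of a large regular
graph}, Linear Algebra Appl. 40 (1981), 203--216.

\bibitem{OpenAI}
OpenAI, preprint on the isomorphism problem for the free group factors (2026);
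cited from memory, for attribution only.

\bibitem{Popa}
S.~Popa, \emph{On a class of type $\mathrm{II}_1$ factors with Betti numbers
invariants}, Ann. of Math. 163 (2006), 809--899.

\bibitem{Shl}
D.~Shlyakhtenko, \emph{Von Neumann algebras of sofic groups with
$\beta_1^{(2)}=0$ are strongly $1$-bounded}, J. Operator Theory 85 (2021),
217--228.

\bibitem{Szarek}
S.~J.~Szarek, \emph{Metric entropy of homogeneous spaces}, Banach Center Publ.
43 (1998), 395--410.

\bibitem{Ver}
R.~Vershynin, \emph{High-Dimensional Probability}, Cambridge University Press,
2018.

\bibitem{Voi96}
D.~Voiculescu, \emph{The analogues of entropy and of Fisher's information
measure in free probability theory III: the absence of Cartan subalgebras},
Geom. Funct. Anal. 6 (1996), 172--199.

\bibitem{Voi98}
D.~Voiculescu, \emph{A strengthened asymptotic freeness result for random
matrices with applications to free entropy}, Int. Math. Res. Not. (1998), no.~1,
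41--63.

\end{thebibliography}

\end{document}
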